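\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\del}{\partial}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\hv}{\hat v}
\newcommand{\wt}{\widetilde}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{\bf\Large Large solutions to the relativistic Vlasov-Maxwell equations:\\
uniform weighted energy bounds and dispersion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the relativistic Vlasov-Maxwell equations in $\RR^{1+3}$ without smallness, symmetry or compact support assumptions. We show that a plasma of finite energy disperses and has an asymptotic velocity distribution. If the initial energy, Coulomb tail excluded, has a first moment, then the field energy in timelike cones decays at the optimal rate $t^{-1}$, and the rescaled field converges weakly to a superposition of moving Coulomb fields. These results hold for all global classical solutions, and for a global weak solution which we construct from any data. The main tool is the mass term in the ghost weight energy estimate, which compensates for the lack of scaling invariance.
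\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Model problem and main results}

The relativistic Vlasov-Maxwell system describes a collisionless plasma. For finitely many species, with masses $m_\alpha>0$, charges $q_\alpha\in\RR$ and densities $f_\alpha(t,x,v)\ge0$, $x,v\in\RR^3$, it takes the form
\begin{equation}\label{eq:VM}
\begin{gathered}
\del_t f_\alpha+\hv\cdot\nabla_x f_\alpha+\frac{q_\alpha}{m_\alpha}(E+\hv\times B)\cdot\nabla_v f_\alpha=0,\\
\del_tE-\nabla\times B=-j,\qquad \del_tB+\nabla\times E=0,\qquad \nabla\cdot E=\rho,\qquad \nabla\cdot B=0,
\end{gathered}
\end{equation}
where $v^0=\sqrt{1+|v|^2}$, $\hv=v/v^0$ and $(\rho,j)=\sum_\alpha q_\alpha\int(1,\hv)f_\alpha\,dv$. We write $r=|x|$, $\omega=x/r$, $F=(E,B)$, and we denote the open unit ball of $\RR^3$ by $\BB$. The mass and energy densities are
\[
n=\int f\,dv,\qquad e=\int v^0f\,dv+\tfrac12|F|^2,\qquad\text{with } f=\sum_\alpha m_\alpha f_\alpha .
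\]
Data $(f_{\alpha,0},E_0,B_0)$ at $t=0$ are called \emph{admissible} if $0\le f_{\alpha,0}\in L^\infty$, the two divergence constraints hold, and $\Ecal=\int e(0)\,dx<\infty$. A solution is \emph{classical} if it is $C^1$ and the $v$-support of $f$ is bounded locally uniformly in $(t,x)$. A \emph{weak} solution is a distributional solution which is weakly continuous in time, has bounded $f$ and bounded energy, and obeys the continuity equation for each species. Constants in $\lesssim$ may depend on $m_\alpha$, $q_\alpha$, $\Ecal$ and $\|f(0)\|_{L^\infty}$.

Let $Q=\int\rho(0)\,dx$. Fix a smooth function $\chi$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$, and define the Coulomb tail
\begin{equation}\label{eq:tail}
\bar E=\chi(r-t)E_Q,\qquad E_Q=\frac{Q\,\omega}{4\pi r^2}.
\end{equation}
A tilde on a quantity means that $E$ is replaced by $\wt E=E-\bar E$. The localisation of the data is measured by
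\[
W(t)=1+\int\min\{r,t\}\,\wt e(0,x)\,dx .
\]
By dominated convergence, $W(t)=o(t)$ for all admissible data. The function $W$ is bounded if, for instance, $f(0)$ has compact support and $F(0)$ differs from the electrostatic field of $\rho(0)$ by a field in $L^2((1+r)dx)$. Finally we set
\[
\xi=\frac{x}{\max\{t,r\}},\qquad
D=\tfrac12|\hv-\xi|^2+\tfrac12\Big(\frac1{v^0}-\sqrt{1-|\xi|^2}\Big)^2,\qquad
g=\tfrac12|E+\omega\times B|^2+\tfrac12(\omega\cdot B)^2 .
\]
Thus $D$ measures how far a particle is from free motion out of the origin, and $g$ measures how far the field is from outgoing radiation.

The question we address is whether a plasma of arbitrary size disperses, and if so at which rate and towards which state.

\begin{theorem}\label{thm:1}
For any admissible data, the system \eqref{eq:VM} has a global weak solution with the following properties. Every global classical solution with admissible data has them as well.
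\begin{enumerate}
\item[(a)] For all $t\ge1$,
\begin{equation}\label{eq:main}
t\iint v^0Df\,dxdv+\int\Big(\min\{t,|t-r|\}\,|F|^2+t\,g\Big)dx+\int_0^t\!\!\iint Df\,dxdvdt'\lesssim W(t).
\end{equation}
\item[(b)] The plasma disperses: $\|n(t)\|_{L^{4/3}}\lesssim (W(t)/t)^{1/4}\to0$ as $t\to\infty$.
\item[(c)] There is a finite measure $\nu$ on $\BB$ such that, for every bounded continuous $\varphi$,
\[
\lim_{t\to\infty}\iint\varphi(x/t,\hv)f\,dxdv=\int_\BB\varphi(\eta,\eta)\,d\nu(\eta).
\]
\end{enumerate}
\end{theorem}

When $W$ is bounded, \eqref{eq:main} is a uniform weighted energy bound, and it determines the asymptotic state. Recall that a unit charge moving along $x=t\eta$, $\eta\in\BB$, has the field $t^{-2}(E_\eta,\eta\times E_\eta)(x/t)$, where
\[
E_\eta(y)=\frac{(1-|\eta|^2)(y-\eta)}{4\pi\big(|y-\eta|^2-|\eta\times y|^2\big)^{3/2}} .
\]

\begin{theorem}\label{thm:2}
Consider a solution as in Theorem \ref{thm:1}, and assume $\sup_tW(t)<\infty$. Constants may now depend on this supremum.
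\begin{enumerate}
\item[(a)] There are finite measures $\nu_\alpha$ on $\BB$ such that, for $t\ge1$,
\[
\Big|\iint\varphi(x/t,\hv)f_\alpha\,dxdv-\int_\BB\varphi(\eta,\eta)\,d\nu_\alpha(\eta)\Big|\lesssim t^{-1/2}\|\varphi\|_{W^{1,\infty}} .
\]
\item[(b)] Let $\mu=\sum_\alpha q_\alpha\nu_\alpha$. As $t\to\infty$,
\[
t^2F(t,t\,\cdot)\rightharpoonup F_\infty:=\int_\BB(E_\eta,\eta\times E_\eta)\,d\mu(\eta)\qquad\text{weakly in }L^2_{\rm loc}(\BB).
\]
If $\mu\ne0$, which is the case whenever $Q\ne0$, then for $\kappa<1$ close to $1$ there are $c,C>0$ such that
\begin{equation}\label{eq:sharp}
c\,t^{-1}\le\int_{r\le\kappa t}|F|^2\,dx\le C\,t^{-1}\qquad\text{for all large }t.
\end{equation}
\item[(c)] Suppose that the solution is classical. Then $f_{\alpha,0}$-almost every particle trajectory satisfies $X(t)=t\eta+o(t^{1/2})$ for some $\eta\in\BB$. If $\mu\ne0$, then for some $c>0$
\begin{equation}\label{eq:log}
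\iint v^0|x-t\hv|\,f\,dxdv\ge c\log t\qquad\text{for all large }t.
\end{equation}
\end{enumerate}
\end{theorem}

The integral in \eqref{eq:log} is finite and constant for free transport from the same data. So the long-range effect of the field is present in every charged classical solution covered by Theorem \ref{thm:2}, whatever its size.

Our proof rests on the idea of Dong \cite{Dong1,Dong2} that Alinhac's ghost weight \cite{Alinhac}, applied to a massive field, controls the spacetime integral of the mass term itself. In \cite{Dong2} this is combined with the scaling vector field to obtain uniform energy bounds for small Klein-Gordon-Zakharov solutions, on flat slices and without compact support. For a plasma the mass term is $\int f/v^0\,dv$, and it is exactly the error in the scaling identity. Its ghost weight estimate holds for the full nonlinear system, which is why no smallness is needed here.

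\subsection{Brief history and motivation}

We begin with the existence theory. DiPerna and Lions \cite{DL} constructed global weak solutions; see also Rein \cite{Rein04}. Glassey and Strauss \cite{GS86} showed that classical solutions persist as long as the momenta stay bounded. A recent preprint \cite{OAI} proves global existence of classical solutions for one species and smooth data of any size, with $f(0)$ compactly supported. Our theorems apply to those solutions, but our proofs do not use \cite{OAI}.

The large time behaviour has been understood in perturbative or symmetric situations. Dilute and nearly neutral plasmas were treated in \cite{GS87,GSch}, and perturbations of solutions already known to decay in \cite{Rein90}. The support conditions were removed by Bigorgne \cite{Big1} and Wang \cite{Wang}, and Wei and Yang \cite{WY} allowed a large field with a small particle density. In the dilute regime, modified scattering was proved by Bigorgne \cite{Big2} and by Pankavich and Ben-Artzi \cite{PB}. For large spherically symmetric plasmas, where the field is electrostatic, see Horst \cite{Horst} and Pankavich \cite{Pank}. Dilation identities and local decay estimates for large plasmas go back to Glassey and Strauss \cite{GS84}.

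The closest earlier results concern the nonrelativistic, repulsive Vlasov-Poisson system. For large data, Illner and Rein \cite{IR} and Perthame \cite{Per} proved
\begin{equation}\label{eq:IRP}
\iint|v-x/t|^2f\,dxdv+\int|E|^2\,dx\lesssim t^{-1}.
\end{equation}
To our knowledge, no counterpart of \eqref{eq:IRP} was known for \eqref{eq:VM}, nor was it known that the density of a general large solution tends to zero. There are three obstacles. The mass breaks the scaling symmetry, the scaling vector field is spacelike for $r>t$, and the Coulomb tail makes the first moment of the energy infinite. Estimate \eqref{eq:main} provides the counterpart. Section \ref{sec:comp} explains how each obstacle is removed.

\subsection{Reformulation of the Vlasov-Maxwell equations}

We will work with the moments of the system. Set $J=\int\hv f\,dv$ and
\[
p=\int vf\,dv+E\times B,\qquad
\sigma=\int v\otimes\hv\,f\,dv+\tfrac12|F|^2I-E\otimes E-B\otimes B .
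\]
Classical solutions satisfy the conservation laws
\begin{equation}\label{eq:cons}
\del_tn+\nabla\cdot J=0,\qquad \del_te+\nabla\cdot p=0,\qquad \del_tp+\nabla\cdot\sigma=0 .
\end{equation}
The subtraction of the tail \eqref{eq:tail} is borrowed from Lindblad and Sterbenz \cite{LS}. The pair $(\bar E,0)$ solves Maxwell's equations with charge and current
\[
\bar\rho=\frac{Q\chi'(r-t)}{4\pi r^2},\qquad \bar j=\bar\rho\,\omega .
\]
Hence $(\wt E,B)$ has the sources $(\rho-\bar\rho,\,j-\bar j)$, while the particles are driven by $(\wt E+\bar E,B)$. It follows that
\begin{equation}\label{eq:cons2}
\del_t\wt e+\nabla\cdot\wt p=j\cdot\bar E+\bar j\cdot\wt E,\qquad
\del_t\wt p+\nabla\cdot\wt\sigma=\rho\bar E+\bar\rho\wt E+\bar j\times B .
\end{equation}
Note that $\wt E=E$ for $r\le t+1$.

\subsection{Some unsolved problems}

Our estimates are in integral norms. We do not prove pointwise decay of the field, convergence of the momentum along individual trajectories, or an upper bound matching \eqref{eq:log}. Modified scattering for large data therefore remains open. We also do not show that the energy near the light cone is carried entirely by a free Maxwell field. Finally, among weak solutions we treat only the limits of the scheme in Section \ref{sec:reg}, since \eqref{eq:cons} is not known for all weak solutions.

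\subsection*{Outline}

Section \ref{sec:pre} collects the basic identities and constructs the weak solutions. Section \ref{sec:comp} compares our estimate with those for the Klein-Gordon and Vlasov-Poisson equations. Both theorems are proved in Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:pre}

\subsection{Basic notations}

For a vector $u$ we write $u_r=u\cdot\omega$ and $u_\perp=u-u_r\omega$. We also set $\sigma_{rr}=\omega\cdot\sigma\omega$ and $e_F=\frac12|F|^2$. We have $g=e_F-(E\times B)_r$, and $(v^0-v_r)(v^0+v_r)\ge1$ gives $v^0-v_r\ge1/(2v^0)$. Therefore
\begin{align}
e-\tr\sigma&=\int\frac f{v^0}\,dv,\label{eq:trace}\\
e-p_r&=\int(v^0-v_r)f\,dv+g\ \ge\ \frac12\int\frac f{v^0}\,dv+\frac12E_r^2 .\label{eq:good}
\end{align}
The field part of $\sigma_{rr}$ is $e_F-E_r^2-B_r^2$, which leads to
\begin{equation}\label{eq:pos}
\begin{gathered}
|p|\le e,\qquad \sigma_{rr}\le\tr\sigma\le e,\\
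h:=e-2p_r+\sigma_{rr}=\int\frac{(v^0-v_r)^2}{v^0}f\,dv+|E_\perp+\omega\times B|^2\ge0 .
\end{gathered}
\end{equation}
These relations are algebraic, so they also hold with tildes. Since $(\hv,1/v^0)$ and $(\xi,\sqrt{1-|\xi|^2})$ are unit vectors in $\RR^4$,
\begin{equation}\label{eq:D}
D=1-\xi\cdot\hv-\frac{\sqrt{1-|\xi|^2}}{v^0}\in[0,2].
\end{equation}
In particular $D=1-\hv_r$ for $r\ge t$.

The characteristics of a classical solution have speed less than one, so they exist as long as the solution does. They preserve Lebesgue measure, and hence $\|f_\alpha(t)\|_{L^1}$ and $\|f_\alpha(t)\|_{L^\infty}$ are constant.

\subsection{Energy estimates}

The first estimate is the kinetic version of the ghost weight estimate of \cite{Dong1,Dong2}. It is also an average of the flux bounds on light cones which are used, for example, in \cite{LuS}.

\begin{proposition}[Ghost weight estimate]\label{prop:ghost}
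Let $w\ge0$ be bounded, Lipschitz and nondecreasing. A classical solution satisfies
\[
\int w(r-T)\,e(T)\,dx+\int_0^T\!\!\int w'(r-t)\,(e-p_r)\,dxdt\le\int w(r)\,e(0)\,dx .
\]
In particular $\int e(T)\,dx\le\Ecal$.
\end{proposition}

\begin{proof}
Multiply the energy law by $w(r-t)\psi(r+t)$, where $\psi$ is a nonincreasing cutoff. The term containing $\psi'$ is $w\psi'(e+p_r)\le0$. Integrate and let $\psi\uparrow1$.
\end{proof}

The next identity follows the use of convex functions of $x/t$ in many-body scattering by Graf \cite{Graf} and Derezi\'nski \cite{Der}. With $y=x/t$, set
\[
\Sigma=\sigma-y\otimes p-p\otimes y+e\,y\otimes y .
\]
Its particle part is $\int v^0(\hv-y)\otimes(\hv-y)f\,dv$. Its field part has trace $(1+|y|^2)e_F-2y\cdot(E\times B)$. Thus
\begin{equation}\label{eq:trS}
\tr\Sigma\ge\int v^0|\hv-y|^2f\,dv+(1-|y|)^2e_F .
\end{equation}

\begin{lemma}\label{lem:virial}
Suppose that $\nabla\varphi$ and $\varphi-y\cdot\nabla\varphi$ are bounded and Lipschitz on $\RR^3$. For a classical solution and $t\ge1$, the quantity
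\[
\Gcal_\varphi(t)=\int\big[\varphi(y)\,e+\nabla\varphi(y)\cdot(p-ye)\big]\,dx
\]
is bounded and satisfies $\Gcal_\varphi'(t)=t^{-1}\int\nabla^2\varphi(y):\Sigma\,dx$.
\end{lemma}

\begin{proof}
The densities in \eqref{eq:cons} are bounded in $L^1(dx)$, so these laws can be tested against bounded Lipschitz weights. It remains to use $\del_ty=-y/t$ and $\nabla_y(\varphi-y\cdot\nabla\varphi)=-\nabla^2\varphi\,y$.
\end{proof}

\subsection{An interpolation inequality}

\begin{lemma}\label{lem:interp}
If $0\le f\le M$ and $A>0$, then at each point $(t,x)$ with $x\neq0$,
\[
n^{4/3}\le C\Big(\frac MA\Big)^{1/3}I,\qquad I=\int\Big(v^0+A\frac{|v_\perp|^2}{v^0}\Big)f\,dv .
\]
\end{lemma}

\begin{proof}
Where the bracket is at most $R$, we have $|v_r|\le R$ and $|v_\perp|^2\le R^2/A$. Hence $n\le2\pi MR^3/A+I/R$. Take $R^4=AI/M$.
\end{proof}

\subsection{Weak solutions and commutator estimates}\label{sec:reg}

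We use the regularisation of \cite{Rein04}. Let $\theta_\delta$, $0<\delta<1$, be a standard even, nonnegative mollifier in $x$, supported in $\{r\le\delta\}$. The \emph{regularised system} is \eqref{eq:VM} with $F$ replaced by $\theta_\delta*F$ in the Vlasov equations, and $(\rho,j)$ replaced by $\theta_\delta*(\rho,j)$ in Maxwell's equations. Its data are $f_{\alpha,0}$ and $\theta_\delta*F(0)$.

\begin{lemma}\label{lem:reg}
The regularised system has a global solution. It conserves the energy and the $L^1$ and $L^\infty$ norms of $f_\alpha$, and it satisfies the first law in \eqref{eq:cons}. The other two laws hold with right-hand sides $\varepsilon$ such that
\begin{equation}\label{eq:comm}
\Big|\int\phi\,\varepsilon(t)\,dx\Big|\lesssim\delta^{1/4}\|\nabla\phi\|_{L^\infty}
\end{equation}
for all bounded Lipschitz functions $\phi$, uniformly in $t$.
\end{lemma}

\begin{proof}
Given $F\in C([0,T];L^2)$, the mollified force is bounded and Lipschitz, and it defines a measure preserving flow $(X,V)$. The resulting mollified current is
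\[
\sum_\alpha q_\alpha\iint\hat V\,\theta_\delta(\cdot-X)\,f_{\alpha,0}.
\]
It is bounded in every $H^k$, independently of $F$. For two fields $F,F'$ in a bounded set, Gronwall's inequality shows that the currents differ in $L^2$ by at most $C_{\delta,T}\int_0^t\|F-F'\|_{L^2}\,dt'$. So Picard iteration converges on $[0,T]$ for every $T$. The constraints propagate by the continuity equation.

The right-hand sides of the energy and momentum laws are
\[
j\cdot(\theta_\delta*E)-(\theta_\delta*j)\cdot E,\qquad
\rho\,(\theta_\delta*E)-(\theta_\delta*\rho)E+j\times(\theta_\delta*B)-(\theta_\delta*j)\times B .
\]
The first has integral zero, so the energy is conserved. Lemma \ref{lem:interp} with $A=1$ then bounds $\rho$ and $j$ in $L^{4/3}$. Since $\theta_\delta$ is even and $\|\theta_\delta\|_{L^{4/3}}=C\delta^{-3/4}$, Young's inequality gives
\begin{align*}
\Big|\int\phi\,\big(u\,(\theta_\delta*u')-(\theta_\delta*u)\,u'\big)dx\Big|
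&\le\delta\|\nabla\phi\|_{L^\infty}\int|u|\,(\theta_\delta*|u'|)\,dx\\
&\lesssim\delta^{1/4}\|\nabla\phi\|_{L^\infty}\|u\|_{L^{4/3}}\|u'\|_{L^2}.
\end{align*}
This proves \eqref{eq:comm}.
\end{proof}

Consequently, Proposition \ref{prop:ghost} and the integrated form of Lemma \ref{lem:virial} hold for the regularised solutions up to errors which tend to zero with $\delta$ on each bounded time interval. We denote such errors by $o_\delta(1)$.

We recall the averaging lemma of \cite{DL}, in its relativistic form \cite{Rein04}. Suppose that $u,u_0,u_1\in L^2(\RR^{1+3}\times\{|v|<R\})$ satisfy $\del_tu+\hv\cdot\nabla_xu=u_0+\nabla_v\cdot u_1$, and let $\psi\in C_c^\infty(\{|v|<R\})$. Then the $H^{1/4}(\RR^{1+3})$ norm of $\int u\psi\,dv$ is bounded by a constant times the sum of the three $L^2$ norms.

\begin{lemma}\label{lem:limit}
Along a sequence $\delta\to0$, the regularised solutions converge to a global weak solution of \eqref{eq:VM}. For every $t$, the fields converge weakly in $L^2$, and $\iint\varphi f_\alpha\,dxdv$ converges for all bounded continuous $\varphi(x,v)$.
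\end{lemma}

\begin{proof}
The uniform bounds and the equations give equicontinuity in time with values in distributions. So a subsequence converges for every $t$, weakly in $L^2$ for $F$ and weakly-$*$ in $L^\infty$ for $f_\alpha$. The measures $f_\alpha(t)\,dxdv$ are tight in $v$ by the energy bound, and in $x$ because $|\dot X|<1$. This gives the last assertion, and lets us pass to the limit in Maxwell's equations and the continuity equations. The averaging lemma, applied to $f_\alpha$ times a cutoff in time, shows that velocity averages converge strongly in $L^2_{\rm loc}$. This handles the product of $f_\alpha$ with the weakly convergent force.
\end{proof}

From now on, the weak solution is the one given by Lemma \ref{lem:limit}.

\section{Comparison with the Klein-Gordon and Vlasov-Poisson equations}\label{sec:comp}

This section only motivates the choices made in Section \ref{sec:proof}.

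\paragraph{The mass term.}
For a Klein-Gordon field $\phi$ of mass $m$, the ghost weight controls $m^2\iint w'\phi^2\,dxdt$. By \eqref{eq:good}, Proposition \ref{prop:ghost} controls $\iiint w'f/v^0\,dvdxdt$. Since $dt/v^0$ is the element of proper time, this bounds the total proper time which the particles spend near a light cone. The same density appears when the scaling vector field is used as a multiplier:
\begin{equation}\label{eq:scaling}
\del_t(te-x\cdot p)+\nabla\cdot(tp-\sigma x)=\int\frac f{v^0}\,dv .
\end{equation}
For $r>t$, adding a large multiple of the ghost weighted energy $(r-t)e$ makes the density in \eqref{eq:scaling} positive and absorbs the right-hand side.

\paragraph{The Coulomb tail.}
The tail produces the error $\iint_{r>t+1}r^{-1}n\,dxdt$. Mass conservation bounds it only by $\log t$. However,
\[
r^{-1}n\le\Big(\int\frac f{v^0}\,dv\Big)^{1/2}\Big(r^{-2}\int v^0f\,dv\Big)^{1/2}.
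\]
The first factor is controlled by the ghost weight, and the second is square integrable over the region. This is how the logarithm is removed in \cite{Dong2} for the product of a wave and a Klein-Gordon component.

\paragraph{Inside the cone.}
For $r<t$, the right-hand side of \eqref{eq:scaling} is not integrable in time. Here we put a weight on the particle current instead. Along any timelike curve, $s=\sqrt{t^2-r^2}$ grows at least as fast as proper time, so subtracting $sn$ reverses the sign of the source. The density stays nonnegative, because $tv^0-x\cdot v-s=tv^0D$. For small velocities this is approximately $\frac t2|v-x/t|^2$, as in \eqref{eq:IRP}.

\section{The weighted energy argument}\label{sec:proof}

\subsection{The weighted energy}

Set $a=t+4(r-t)_+$ and $s=\sqrt{(t^2-r^2)_+}$, and define
\[
\ell=a\,\wt e-x\cdot\wt p-s\,n,\qquad k=a\,\wt p-\wt\sigma x-s\,J .
\]

\begin{lemma}\label{lem:coer}
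We have $\ell(0,x)\le5r\,\wt e(0,x)$ and
\begin{equation}\label{eq:coer}
\ell\ge t\int v^0Df\,dv+|t-r|\,\wt e_F+r\,\wt g .
\end{equation}
In the region $r>t$ we also have $\ell+k_r\ge0$ and $\ell-k_r\ge r\wt h$.
\end{lemma}

\begin{proof}
The first bound follows from $|\wt p|\le\wt e$. For $r\le t$, \eqref{eq:coer} is an equality by \eqref{eq:D}. For $r>t$ we have $a-r=3(r-t)$ and $s=0$. Hence $\ell=3(r-t)\wt e+r(\wt e-\wt p_r)$, and \eqref{eq:coer} follows from \eqref{eq:good} and \eqref{eq:D}. In the same region
\[
\ell+k_r=(a-r)(\wt e+\wt p_r)+r(\wt e-\wt\sigma_{rr}),\qquad
\ell-k_r=(a-r)(\wt e-\wt p_r)+r\wt h,
\]
and we conclude by \eqref{eq:pos}.
\end{proof}

\begin{lemma}\label{lem:diff}
A classical solution satisfies $\del_t\ell+\nabla\cdot k+\mathcal B\le\mathcal R$, where $\mathcal R\ge0$, $\int\mathcal R\,dx\lesssim(1+t)^{-2}$, and
\[
\mathcal B=\frac ts\int Df\,dv\quad\text{for }r<t,\qquad
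\mathcal B=\wt e-\wt p_r\quad\text{for }r>t .
\]
In both regions $\mathcal B\ge\int Df\,dv$.
\end{lemma}

\begin{proof}
The weights $a$ and $s$ are continuous and belong to $W^{1,1}_{\rm loc}$, so no term is supported on $r=t$. For $r<t$, \eqref{eq:cons}, \eqref{eq:trace} and \eqref{eq:D} give
\[
\del_t\ell+\nabla\cdot k=\int\Big(\frac1{v^0}-\frac{t-x\cdot\hv}{s}\Big)f\,dv=-\frac ts\int Df\,dv .
\]
For $r>t$ we use \eqref{eq:cons2} and \eqref{eq:trace}. Since $x\cdot(\bar j\times B)=0$,
\[
\del_t\ell+\nabla\cdot k=\int\frac f{v^0}\,dv-4(\wt e-\wt p_r)+\mathcal S,\qquad
\mathcal S=(aj_r-r\rho)\bar E_r+(a-r)\bar\rho\,\wt E_r .
\]
By \eqref{eq:good}, the first two terms add up to at most $-2(\wt e-\wt p_r)$. Next, $a\le4r$ and $|\rho|+|j|\lesssim n$, while $a-r\le6$ on the support of $\bar\rho$. Therefore
\[
|\mathcal S|\le C\,r^{-1}n\,\one_{r\ge t+1}+C\,r^{-2}|\wt E_r|\,\one_{1\le r-t\le2}
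\le\frac14\int\frac f{v^0}\,dv+\frac14\wt E_r^2+\mathcal R,
\]
where
\[
\mathcal R=C\,r^{-2}\,\one_{r\ge t+1}\int v^0f\,dv+C\,r^{-4}\,\one_{1\le r-t\le2} .
\]
By \eqref{eq:good} again, $|\mathcal S|\le\frac12(\wt e-\wt p_r)+\mathcal R$, which proves the inequality. The bound on $\int\mathcal R\,dx$ follows from the energy bound. The last assertion follows from $s\le t$ for $r<t$, and from $v^0-v_r=v^0D$ for $r>t$.
\end{proof}

\subsection{The uniform bounds}

\begin{proposition}\label{prop:main}
For a classical solution and $T\ge1$, the estimate \eqref{eq:main} holds at time $T$, and
\begin{equation}\label{eq:shell}
\int_0^T\!\!\int_{t<r<t+1}\big(rh+e-p_r\big)\,dxdt\lesssim W(T).
\end{equation}
For the regularised solutions, \eqref{eq:main} holds with an additional term $o_\delta(1)$ on the right. For the weak solution it holds as stated.
\end{proposition}

\begin{proof}
\textbf{Step 1.} We first consider the region $r\le2T$. Let $w(z)=1+\min\{z_+,1\}$. Let $\psi$ be Lipschitz and nonincreasing, with $\psi=1$ on $[0,3T]$ and $\psi=0$ on $[4T,\infty)$. Multiplying the inequality of Lemma \ref{lem:diff} by $w(r-t)\psi(r+t)$ gives
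\[
\del_t(w\psi\ell)+\nabla\cdot(w\psi k)+w\psi\mathcal B+w'\psi\,(\ell-k_r)-w\psi'\,(\ell+k_r)\le2\mathcal R .
\]
For $t\le T$, both $w'$ and $\psi'$ vanish in $r<t$, and $\psi=1$ for $r\le2T$. We integrate over $[0,T]\times\RR^3$ and apply Lemma \ref{lem:coer} to obtain
\[
\int_{r\le2T}\ell(T)\,dx+\int_0^T\!\!\int_{r\le2T}\big(\mathcal B+\one_{t<r<t+1}\,r\wt h\big)\,dxdt
\lesssim1+\int_{r\le4T}r\,\wt e(0)\,dx\lesssim W(T).
\]
This contains \eqref{eq:shell}.

It also gives the part of \eqref{eq:main} coming from $r\le2T$, with $\wt E$ in place of $E$. Indeed, we use \eqref{eq:coer}, and we bound $T\wt g$ by $2r\wt g$ if $r\ge T/2$ and by $4(T-r)\wt e_F$ if $r\le T/2$. The tildes can be dropped because $T\|\bar E(T)\|_{L^2}^2\lesssim1$.

\textbf{Step 2.} We apply Proposition \ref{prop:ghost} with a weight which rises linearly from $0$ at $T/2$ to $1$ at $T$. For $t\le T$ it yields
\[
\int_{r\ge2T}e(t)\,dx\le\int_{r\ge T/2}e(0)\,dx\lesssim\frac{W(T)}T .
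\]
Since $D\le2$ and $g\le2e_F$, this controls the part of \eqref{eq:main} coming from $r\ge2T$.

\textbf{Step 3.} For a regularised solution, \eqref{eq:cons2} acquires the errors $\varepsilon$ of Lemma \ref{lem:reg}. It also acquires the terms $(\theta_\delta*j-j)\cdot\bar E$ and $(\theta_\delta*\rho-\rho)\bar E$. In Step 1 these laws are tested against $w\psi a$ and $w\psi x$, which are Lipschitz and compactly supported in $x$. The errors $\varepsilon$ contribute $O_T(\delta^{1/4})$ by \eqref{eq:comm}. The other two terms contribute $O_T(\delta)$, since $\bar E$ is smooth and $\rho,j$ are bounded in $L^1$.

The weight $s$ multiplies only the mass law, which is exact. Its contribution can be computed along characteristics, on which $s$ is nondecreasing and absolutely continuous. The value of $W(T)$ for the mollified data converges to $W(T)$. So Steps 1 and 2 give \eqref{eq:main} up to $o_\delta(1)$.

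Finally, each term on the left of \eqref{eq:main} is the integral of $f$ against a nonnegative continuous weight, or of a nonnegative quadratic form in $F$. Such terms are lower semicontinuous under the convergence in Lemma \ref{lem:limit}, so \eqref{eq:main} holds for the weak solution.
\end{proof}

The definition of $D$ gives $1\le v^0\big(\sqrt{1-|\xi|^2}+\sqrt{2D}\big)$. Together with \eqref{eq:main}, this shows that little mass travels at nearly the speed of light:
\begin{equation}\label{eq:tight}
\int_{r\ge\kappa t}n\,dx\lesssim\sqrt{1-\kappa^2}+(W(t)/t)^{1/2},\qquad 0<\kappa\le1,\quad t\ge1 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Part (a) is contained in Lemma \ref{lem:limit} and Proposition \ref{prop:main}. Since $\xi$ is parallel to $\omega$, we have $|v_\perp|^2/v^0\le2v^0D$. So (b) follows from (a) and Lemma \ref{lem:interp} with $A=t/W(t)$.

We prove (c) first for a classical solution. Let $\varphi_0(y)=|y|^2/2$ for $|y|\le1$ and $\varphi_0(y)=|y|-1/2$ for $|y|>1$. Then
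\[
\nabla^2\varphi_0:\Sigma=\tr\Sigma\quad\text{for }|y|<1,\qquad
\nabla^2\varphi_0:\Sigma=\frac{\tr\sigma-\sigma_{rr}}{|y|}\ge0\quad\text{for }|y|>1 .
\]
Let $\varphi\in C_c^\infty(\BB)$. By \eqref{eq:trS}, there is a constant $K$ with $|\nabla^2\varphi:\Sigma|\le K\,\nabla^2\varphi_0:\Sigma$ everywhere. Lemma \ref{lem:virial} shows that $K\Gcal_{\varphi_0}\pm\Gcal_\varphi$ are bounded and nondecreasing. Hence $\Gcal_\varphi(t)$ converges as $t\to\infty$.

Put $\gamma(y)=(1-|y|^2)^{-1/2}$. On the support of $\varphi$ we have
\[
|v^0-\gamma|\le\gamma\,v^0\sqrt{2D},\qquad |p-ye|\le\int v^0\sqrt{2D}\,f\,dv+2e_F .
\]
So \eqref{eq:main} and the Cauchy-Schwarz inequality give
\begin{equation}\label{eq:compare}
\Big|\Gcal_\varphi(t)-\int(\varphi\gamma)(x/t)\,n\,dx\Big|\le C_\varphi\,(W(t)/t)^{1/2}\to0 .
\end{equation}
Thus $\int(\varphi\gamma)(x/t)\,n\,dx$ converges.

For the weak solution, we pass to a further subsequence along which $\Gcal_{\varphi_0}$ and $\Gcal_\varphi$ converge at all rational $t\ge1$. The monotonicity and \eqref{eq:compare} hold up to $o_\delta(1)$, so they pass to the limit. Therefore $\int(\varphi\gamma)(x/t)\,n\,dx$ converges as $t\to\infty$ through the rationals. By continuity in $t$, it converges without this restriction.

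In both cases $\varphi\gamma$ is an arbitrary element of $C_c^\infty(\BB)$. By \eqref{eq:tight}, the measures $t^3n(t,ty)\,dy$ then converge, against bounded continuous functions, to a measure $\nu$ on $\BB$. Since $\iint|\hv-\xi|^2f\,dxdv\to0$, and $\xi=x/t$ for $r\le t$, part (c) follows.
\end{proof}

\subsection{The asymptotic state}

In this subsection $W$ is bounded. We treat the particles, the field and the long-range effect in turn.

\begin{lemma}\label{lem:part}
Theorem \ref{thm:2}(a) holds, and so does the statement on trajectories in Theorem \ref{thm:2}(c).
\end{lemma}

\begin{proof}
The derivative $(\del_t+\hv\cdot\nabla_x)\xi$ equals $(\hv-\xi)/t$ for $r<t$ and $\hv_\perp/r$ for $r>t$. In both regions its length is at most $\sqrt{2D}/t$. For $\varphi\in C^1(\overline\BB)$ and $1\le t<t'$, the continuity equation and \eqref{eq:main} yield
\begin{align*}
\Big|\Big[\iint\varphi(\xi)f_\alpha\,dxdv\Big]_t^{t'}\Big|
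&\lesssim\|\nabla\varphi\|_{L^\infty}\Big(\int_t^\infty\frac{d\tau}{\tau^2}\Big)^{1/2}\Big(\int_t^\infty\!\!\iint Df\,dxdvd\tau\Big)^{1/2}\\
&\lesssim t^{-1/2}\|\nabla\varphi\|_{L^\infty}.
\end{align*}
So the image of $f_\alpha(t)\,dxdv$ under $\xi$ converges at this rate to a measure $\nu_\alpha$ on $\overline\BB$. By \eqref{eq:tight}, $\nu_\alpha$ gives no mass to the unit sphere. Replacing $\varphi(x/t,\hv)$ by $\varphi(\xi,\xi)$ costs $O(t^{-1/2})\|\varphi\|_{W^{1,\infty}}$, by \eqref{eq:main} and by \eqref{eq:tight} with $\kappa=1$. This proves (a).

For a classical solution, \eqref{eq:main} and Fubini's theorem show that $\int_1^\infty D\,dt<\infty$ along $f_{\alpha,0}$-almost every characteristic. The same Cauchy-Schwarz argument gives $\xi(t,X(t))=\eta+o(t^{-1/2})$. The distribution of $\eta$ is $\nu_\alpha$, so $|\eta|<1$ almost everywhere. For such a trajectory $\xi=X(t)/t$ when $t$ is large.
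\end{proof}

\begin{lemma}\label{lem:field}
Theorem \ref{thm:2}(b) holds.
\end{lemma}

\begin{proof}
The field $E_\eta$ points away from $\eta$ and has unit flux through spheres centred at $\eta$. Hence $\|E_\eta\|_{L^1(\BB)}\le2$, and $F_\infty$ is well defined in $L^1(\BB)$. We rescale by
\[
F^\lambda(t,x)=\lambda^2F(\lambda t,\lambda x),\qquad(\rho^\lambda,j^\lambda)(t,x)=\lambda^3(\rho,j)(\lambda t,\lambda x),
\]
which preserves Maxwell's equations. As $\lambda\to\infty$ we have three facts.
\begin{itemize}
\item By \eqref{eq:main}, $F^\lambda(t)$ is bounded in $L^2_{\rm loc}(\{r<t\})$, uniformly for $t$ near $1$.
\item By Lemma \ref{lem:part}, $(\rho^\lambda,j^\lambda)(t)$ is bounded in $L^1$ and converges weakly, as a measure, to $\int(1,\eta)\,\delta_{t\eta}\,d\mu(\eta)$ for each $t>0$.
\item Since $\int r\,\wt e(0)\,dx<\infty$, we have $F^\lambda(0)\to(E_Q,0)$ in $L^2(\{r\ge c\})$ for each $c>0$.
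\end{itemize}

Let $\Phi\in C_c^\infty(\{r<t\};\RR^3)$, and let $z$ be the solution of $(\del_t^2-\Delta)z=\Phi$ which vanishes for large $t$. Then $z$ is smooth and has compact support in $\{t\ge0\}$. By Huygens' principle it vanishes near the spacetime origin. Maxwell's equations give, with time integrals over $t>0$,
\begin{align*}
\iint E^\lambda\cdot\Phi&=\iint\big(\rho^\lambda\,\nabla\cdot z+j^\lambda\cdot\del_tz\big)+\int_{t=0}\big(B^\lambda\cdot\nabla\times z-E^\lambda\cdot\del_tz\big),\\
\iint B^\lambda\cdot\Phi&=\iint j^\lambda\cdot\nabla\times z-\int_{t=0}\big(E^\lambda\cdot\nabla\times z+B^\lambda\cdot\del_tz\big).
\end{align*}
The terms at $t=0$ converge to $-\int E_Q\cdot\del_tz$ and $-\int E_Q\cdot\nabla\times z$. The second vanishes because $E_Q$ is a gradient. The first is the pairing of $\Phi$ with the free wave with data $(E_Q,0)$. It vanishes too, since the free wave with data $(1/r,0)$ is $r^{-1}\one_{r>t}$.

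The spacetime terms converge to $\mu$-averages over $\eta$. For fixed $\eta$, the integrand is the pairing of $\Phi$ with the field derived from the retarded potential of $(1,\eta)\,\delta_{t\eta}\one_{t>0}$. In $r<t$ the retarded time is positive, so this is the field of a charge in uniform motion. We conclude that $F^\lambda\to t^{-2}F_\infty(x/t)$ in the sense of distributions on $\{r<t\}$.

For $\phi\in C_c^\infty(\BB;\RR^6)$, Maxwell's equations and the first two facts show that $\int F^\lambda(t)\cdot\phi\,dx$ is uniformly Lipschitz near $t=1$. So the convergence also holds at $t=1$, and it is weak in $L^2_{\rm loc}(\BB)$ by the first fact.

The upper bound in \eqref{eq:sharp} is part of \eqref{eq:main}. The electric part of $F_\infty$ has divergence $\mu$ in $\BB$, and $\mu(\BB)=Q$. So $F_\infty\ne0$ when $\mu\ne0$, and the lower bound follows from weak lower semicontinuity of the norm.
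\end{proof}

\begin{lemma}\label{lem:log}
A classical solution with $\mu\ne0$ satisfies \eqref{eq:log}.
\end{lemma}

\begin{proof}
Let $\zeta(z)=1-\min\{z_+,1\}$, and for $t\ge1$ define
\[
\mathcal V(t)=\int\zeta(r-t)\Big(x\cdot p-\frac{r^2}t\,e\Big)dx .
\]
By \eqref{eq:cons},
\[
\del_t\Big(x\cdot p-\frac{r^2}te\Big)+\nabla\cdot\Big(\sigma x-\frac{r^2}tp\Big)=\tr\Sigma .
\]
It follows that
\[
\mathcal V'(t)=\int\zeta\,\tr\Sigma\,dx-\int_{t<r<t+1}\Big(rh+\frac{r(r-t)}t(e-p_r)\Big)dx .
\]
The last term is integrable on $[1,\infty)$ by \eqref{eq:shell}. By \eqref{eq:trS} and \eqref{eq:sharp}, the first term is at least $c'/t$ for large $t$, with $c'>0$. Hence $\mathcal V(t)\ge c'\log t-C$.

The field contributes to $\mathcal V$ the amount
\[
\int\zeta\Big(\frac rt(t-r)e_F-rg\Big)dx\le\int(t-r)_+\,e_F\,dx\lesssim1 .
\]
The particles contribute
\[
\iint\zeta\,v^0\,\frac xt\cdot(t\hv-x)\,f\,dxdv\le2\iint v^0|x-t\hv|\,f\,dxdv .
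\]
This proves \eqref{eq:log}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Parts (a) and (b) are Lemmas \ref{lem:part} and \ref{lem:field}. Part (c) follows from Lemmas \ref{lem:part} and \ref{lem:log}.
\end{proof}

\end{document}
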